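\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\s}{\mathfrak s}
\newcommand{\st}{\mathfrak t}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Image}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Kbar}{\overline K}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\HFa}{\widehat{HF}}
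\newcommand{\HFLa}{\widehat{HFL}}

\title[Slice knots and four-manifold invariants]
{Slice knots and four-manifold invariants: a converse to the adjunction inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The adjunction inequality of Heegaard Floer theory is sharp in dimension
three, but not for smooth surfaces in dimension four. We show that it
becomes sharp when surfaces are replaced by spheres with one cone point,
and the genus by the invariant $\nu^+$ of the knot at that point. This
holds for every class of positive square in every closed four-manifold with
$b_2^+\geq 2$ which can be built without one- and three-handles. In
particular, the mod $2$ Ozsv\'ath--Szab\'o invariants of such a manifold
vanish if and only if it contains a positively framed trace of a knot with
$V_0=0$. The proof rests on an approximation theorem, which recovers the
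image of a two-handle cobordism map from a single knot. We also give
applications to the simple type condition and to $H$-slice knots.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}

In~\cite{OSprop}, Ozsv\'ath and Szab\'o proved an adjunction inequality for
their three-manifold invariants: each $\SpinC$ structure with non-zero Floer
homology bounds the genus of embedded surfaces from below. They showed soon
afterwards that, with twisted coefficients, these bounds compute the
Thurston norm~\cite{OSgenus}. Their four-manifold invariants~\cite{OStri}
satisfy a similar inequality, but there the converse fails. For instance,
$\CP\#\CP$ has no basic classes, although the minimal genus of its even
classes is unbounded~\cite{Rokhlin}. The aim of this paper is to prove a
converse in dimension four, for surfaces with a cone point.

We work over $\F=\Z/2\Z$. Let $X$ be a smooth, closed, oriented, simply
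connected four-manifold with $b_2^+(X)\geq 2$. For $\s\in\SpinC(X)$, let
$$d(\s)=\frac{c_1(\s)^2-2\chi(X)-3\sigma(X)}{4}.$$
Let $\Phi_X(\s)\in\F$ be the value of the Ozsv\'ath--Szab\'o invariant on
$U^{d(\s)/2}$. This is understood to be zero unless $d(\s)$ is even and
non-negative. We call $\s$ {\em basic} if $\Phi_X(\s)\neq 0$. We identify
$H_2(X;\Z)$ with $H^2(X;\Z)$ throughout.

Let $X^\circ$ be the complement of an open ball in $X$. A knot
$K\subset S^3=\partial X^\circ$ is {\em slice in the class}
$\xi\in H_2(X;\Z)$ if it bounds a smooth disk in $X^\circ$ representing
$\xi$. Equivalently, $\xi$ is represented by a sphere which is smooth except
at one point, where it is the cone on the mirror $\Kbar$. A neighborhood of
this sphere is the trace of $\Kbar$ with framing $\xi\cdot\xi$. In place of
the genus we use the Hom--Wu invariant $\nu^+$. This is the least $s\geq 0$
for which the invariant $V_s$ of Rasmussen and Ni--Wu
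vanishes~\cite{Rasmussen,NiWu,HomWu}, and it is a lower bound for the
four-ball genus.

We say that a closed four-manifold is {\em perfect} if it has a handle
decomposition with no one-handles and no three-handles. The $K3$ surface and
the other elliptic surfaces $E(n)$ are perfect~\cite{GS}. No closed, simply
connected four-manifold is known not to be; see~\cite[Problem~4.18]{Kirby}.

\begin{theorem}
\label{thm:Sharp}
Let $X$ be a perfect four-manifold with $b_2^+(X)\geq 2$, and let
$\xi\in H_2(X;\Z)$ satisfy $\xi\cdot\xi>0$. If $X$ has a basic class, then
$$\min_K\ \big(2\nu^+(\Kbar)-2\big)
=\xi\cdot\xi+\max_{\s}\ \big(\langle c_1(\s),\xi\rangle+d(\s)\big),$$
where $K$ ranges over the knots which are slice in the class $\xi$, and $\s$
ranges over the basic classes. If $X$ has no basic class, then some knot
with $\nu^+(\Kbar)=0$ is slice in the class $\xi$.
\end{theorem}

The inequality ``$\geq$'' is a variant of the relative adjunction inequality
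of Manolescu, Marengon and Piccirillo~\cite{MMP}. The new assertion is that
there is always a knot which attains the bound.

Theorem~\ref{thm:Sharp} is extracted from a statement which applies to every
homology class, and which determines all the $V_s$ at once. Let $R=\F[u,v]$.
To a knot $K\subset S^3$ associate the ideal
$$I(K)=\big(u^{V_s(K)}v^{V_s(K)+s}\ \big|\ s\in\Z\big)\subset R.$$
Call $\s\in\SpinC(X)$ a {\em jump for $\xi$} if $d(\s)$ and $d(\s-\xi)$ are
both non-negative and $\Phi_X(\s)\neq\Phi_X(\s-\xi)$. Let
$$\mathcal J_X(\xi)=\bigcap_{\s\text{ a jump for }\xi}
\big(u^{d(\s)/2+1},\ v^{d(\s-\xi)/2+1}\big),$$
where an empty intersection is $R$.

\begin{theorem}
\label{thm:Ideal}
Let $X$ be a smooth, closed, oriented, simply connected four-manifold with
$b_2^+(X)\geq 2$, and let $\xi\in H_2(X;\Z)$.
\begin{enumerate}
\item Every knot $K$ which is slice in the class $\xi$ satisfies
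$I(\Kbar)\subset\mathcal J_X(\xi)$.
\item If $X$ is perfect, then equality holds for some such knot.
\end{enumerate}
\end{theorem}

After recalling some background in Section~\ref{sec:Background}, we prove the
first part in Section~\ref{sec:Adjunction}. We do this by expressing
$\Phi_X(\s)+\Phi_X(\s-\xi)$ as a residue of the class which the slice disk
defines in knot Floer homology.

For the second part, we have to replace a given knot by a better one in the
same class. In Section~\ref{sec:Local} we describe a local {\em modification}
of a knot $K$ in the complement of a framed link $L\subset Y$. It tangles
$K$ with one component of $L$, without changing the isotopy class of $K$ in
$Y$ or its linking with $L$. A modified knot $K'$ comes with a map $\rho$
from its knot Floer homology to that of $K$, and this map is defined after
surgery on $L$ as well. In Section~\ref{sec:Approx} we show that $\rho$ can
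be made to imitate the entire cobordism determined by $L$. Write $H(Y,K)$
for knot Floer homology over $R$, and $\m=(u,v)$.

\begin{theorem}
\label{thm:Approx}
Let $W$ be the cobordism from $Y_0$ to $Y_n$ obtained by attaching
two-handles along a framed link $L=J_1\cup\dots\cup J_n$. Suppose that the
manifolds $Y_i$ obtained by surgery on $J_1\cup\dots\cup J_i$ are rational
homology spheres for $i=0,\dots,n$. Then for each knot $K\subset Y_0-L$ and
each $M\geq 1$, there is a modification $K'$ of $K$ for which the image of
$\rho\colon H(Y_n,K')\to H(Y_n,K)$ is contained in
$$\sum_{\s\in\SpinC(W)}\Image\big(F_{W,\s}\colon H(Y_0,K)\to H(Y_n,K)\big)
+\m^M H(Y_n,K).$$
The same statement holds for the complexes obtained by setting $u=0$.
\end{theorem}

If $Y_0$ and $Y_n$ are rational homology spheres, the hypothesis on the
other $Y_i$ can be arranged by handleslides. The proofs of
Theorems~\ref{thm:Sharp} and~\ref{thm:Ideal} are completed in
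Section~\ref{sec:Sharp}. We give two applications, which are proved in
Section~\ref{sec:Applications}.

\subsection{First application: vanishing and simple type}

A smooth sphere of positive square forces the invariants of $X$ to
vanish~\cite{FS,OStri}. In a perfect manifold, a singular sphere with this
effect is present whenever they do vanish. Recall that $X$ has {\em simple
type} if $d(\s)=0$ for every basic class.

\begin{cor}
\label{cor:SimpleType}
Let $X$ and $\xi$ be as in Theorem~\ref{thm:Sharp}. The least value of
$V_0(\Kbar)$, over the knots $K$ which are slice in the class $\xi$, is zero
if $X$ has no basic class. Otherwise it is $1+\frac12\max d(\s)$, where $\s$
ranges over the basic classes. In particular:
\begin{enumerate}
\item $\Phi_X$ vanishes identically if and only if $X$ contains a positively
framed trace of a knot with $V_0=0$;
\item $X$ has simple type if and only if it contains a positively framed
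trace of a knot with $V_0\leq 1$.
\end{enumerate}
\end{cor}

Thus, if $X$ is perfect and $\Phi_X\equiv 0$, there is a single knot trace
which embeds in $X$, but in no simply connected manifold with non-zero
invariants. This applies in particular to the other smooth structures on
$X$.

\subsection{Second application: $H$-slice knots}

A knot in $\partial W$ is {\em $H$-slice} in $W$ if it bounds a smooth disk
which is trivial in $H_2(W,\partial W;\Z)$. A knot which is $H$-slice in a
punctured negative-definite manifold has $\tau\leq 0$~\cite{OStau}. There are
gauge-theoretic restrictions of a similar appearance in the $K3$ surface:
the right-handed trefoil is not $H$-slice there~\cite{MMP}, see
also~\cite{IMT}. Nevertheless, we have the following.

\begin{cor}
\label{cor:Tau}
Let $X$ be a perfect four-manifold with $b_2^+(X)>0$, for example the $K3$
surface. Then $\tau$ and $V_0$ are both unbounded above on the knots which
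are $H$-slice in $X^\circ$.
\end{cor}

For a compact, connected, oriented four-manifold $W$ with connected boundary
$Y$, let $\widehat I(W)\subset\HFa(Y)$ be the span of its relative
invariants $\widehat F_{W,\s}(1)$. One knot is enough to control this space.

\begin{cor}
\label{cor:Relative}
Let $W$ be obtained by attaching two-handles to $B^4$, and suppose that
$Y=\partial W$ is a rational homology sphere. Then there is a knot in $Y$,
$H$-slice in $W$, with the following property. If it is $H$-slice in another
four-manifold $W'$ with boundary $Y$, then
$\widehat I(W')\subset\widehat I(W)$.
\end{cor}

\subsection{Relationship with earlier work}

Relative adjunction inequalities in Heegaard Floer theory are due to
Ozsv\'ath and Szab\'o~\cite{OStau}, Zemke~\cite{ZemkeGrading}, Hedden and
Raoux~\cite{HR}, and Manolescu, Marengon and Piccirillo~\cite{MMP}. For
recent obstructions from knot traces, see~\cite{HomWan}. These results
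obstruct the existence of surfaces, whereas ours construct surfaces from the
vanishing of invariants. When $K$ is the unknot, the first part of
Theorem~\ref{thm:Ideal} is the counterpart of the relation of Fintushel and
Stern for embedded spheres~\cite{FS}. The ideal $I(K)$ was considered by
Alishahi and Eftekhary~\cite{AE}.

Two earlier ideas suggested the construction. The first is that $\tau$ of a
Whitehead double records information about a framing of the companion, and
that iterated doubling can combine several such conditions. This is due to
Hedden~\cite{Hedden} and Levine~\cite{Levine}. The second is that a
two-handle can be approximated by a limit of links in its attaching region.
This underlies the computation of skein lasagna
modules~\cite{MN,Chen,RW}. Our main tools are Zemke's link cobordism
maps~\cite{ZemkeFunct} and his version~\cite{ZemkeSurgery} of the surgery
formulas of~\cite{OSinteger,MO}.

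The results have limits. They concern the Ozsv\'ath--Szab\'o invariants
modulo two, and we make no use of the expected relationship with
Seiberg--Witten theory. We do not prove sharpness for manifolds which need
one- or three-handles, should any simply connected ones exist
(cf.\ Remark~\ref{rmk:Handles}). Finally, Corollary~\ref{cor:SimpleType}
reformulates the simple type condition, but does not establish it.

\section{Background}
\label{sec:Background}

\subsection{Knot Floer complexes and cobordism maps}

Knots are oriented, and each carries one pair of basepoints $w,z$. For a
knot $K$ in a rational homology sphere $Y$, let $C(Y,K)$ be the knot Floer
complex~\cite{OSknots,Rasmussen}, summed over all $\SpinC$ structures. It is
a finitely generated free complex over $R$, where $u$ and $v$ record
multiplicities at $w$ and $z$. Its homology is $H(Y,K)$. We omit $Y$ when it
is $S^3$.

When $K$ is null-homologous there is a bigrading $(\gr_w,\gr_z)$, in which
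$u$ and $v$ have degrees $(-2,0)$ and $(0,-2)$. The Alexander grading is
$\frac12(\gr_w-\gr_z)$. For the unknot $O$ we have
$C(Y,O)=CF^-(Y)\otimes_{\F[U]}R$, where $U=uv$. This description also applies
to a torsion $\SpinC$ structure on an arbitrary three-manifold. We normalize
gradings so that $1\in HF^-(S^3)=\F[U]$ has degree zero. For
$K\subset S^3$, we have $C(\Kbar)\simeq\Hom_R(C(K),R)$.

A two-component link $J\cup K$ has a complex $C(Y,J\cup K)$ over
$S=\F[u',v',u,v]$, where $u',v'$ belong to $J$. Let $\n=(u',v',u,v)$. The
homology of the reduction modulo $\n$ is $\HFLa$. Bold letters, as in $\bR$,
$\bC$ and $\bH$, denote completions with respect to $\m$ or $\n$.

We use the following properties of the cobordism maps
of~\cite{ZemkeFunct,ZemkeGrading}. An annulus is always decorated with two
arcs joining its ends.

\begin{enumerate}
\item[(F1)] A decorated link cobordism $(W,A)$ with a $\SpinC$ structure
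$\s$ induces a chain map, well defined up to homotopy, which is linear over
the polynomial ring. The ends may be disconnected or empty, and disjoint
unions give tensor products. If $W$ is cut along a three-manifold $N$ with
$\delta H^1(N)=0$ in $H^2(W)$, then the map is the composite of the maps of
the two pieces. Two-handles attached in the complement of the link act by
counting holomorphic triangles.

\item[(F2)] Let $A$ be an annulus. Setting $v=1$ gives the map
$F^-_{W,\s}$ of~\cite{OStri}, and setting $u=1$ gives $F^-_{W,\s-\PD[A]}$.
If all handles are attached away from a ball containing an unknot $O$, and
$A=O\times[0,1]$, then the map is $F^-_{W,\s}\otimes 1$.

\item[(F3)] Let $A$ be a union of annuli between links whose components are
null-homologous, and let $\s$ be torsion on the ends. Then the map shifts
$\gr_w$ by
$$\tfrac14\big(c_1(\s)^2-2\chi(W)-3\sigma(W)\big).$$
It shifts $\gr_z$ by the same expression with $\s-\PD[A]$ in place of $\s$.
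If each annulus is trivial in $H_2(W,\partial W)$, then the map preserves
all Alexander gradings.
\end{enumerate}

\subsection{Four-manifold invariants}
\label{subsec:Mixed}

We recall the definition of $\Phi_X$ from~\cite{OStri}, see
also~\cite{ZemkeGraph}. Let $W$ be the complement of two balls in $X$. Cut it
as $W_1\cup_N W_2$, where $b_2^+(W_i)>0$ and $\delta H^1(N)=0$. A cobordism
with $b_2^+>0$ induces the zero map on $HF^\infty$. Hence a cycle
$y\in CF^-(N)$ representing $F^-_{W_1,\s}(1)$ is the boundary of some
$y'\in CF^\infty(N)$, and $y'$ defines a class in $HF^+(N)$. When $d(\s)$ is
even and non-negative, $\Phi_X(\s)$ is defined by
\begin{equation}
\label{eq:Mixed}
F^+_{W_2,\s}[y']=\Phi_X(\s)\cdot U^{-d(\s)/2-1}
\ \in\ HF^+(S^3)=\F[U,U^{-1}]/\F[U].
\end{equation}
The result is independent of the choices. There are finitely many basic
classes, and they are permuted by conjugation.

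\subsection{The surgery formula}

Let $J\subset Y$ be a framed knot, and let $Y_J$ be the result of surgery on
it. For a knot $K\subset Y-J$, write
$F_\st\colon\bH(Y,K)\to\bH(Y_J,K)$ for the maps of the two-handle cobordism,
indexed by its $\SpinC$ structures. We need the following consequence of the
surgery formula.

\begin{prop}
\label{prop:Surgery}
Suppose that $Y$ and $Y_J$ are rational homology spheres. Then there is an
$\bR$-linear map
$$\Psi\colon\bH(Y_J,K)\longrightarrow\bH(Y,J\cup K)$$
with $\Ker\Psi\subset\sum_\st\Image F_\st$. It commutes with the maps induced
by two-handles attached in the complement of $J\cup K$. The same holds after
setting $u=0$.
\end{prop}

\begin{proof}
Zemke~\cite[Theorem~1.1]{ZemkeSurgery} proves an equivalence
$$\beta_\lambda\simeq\mathrm{Cone}\big(\beta_0^{E_0}\to\beta_1^{E_1}\big)$$
of Lagrangians with local systems. Here $\beta_\lambda$ is the framing curve
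of $J$, and $\beta_0$, $\beta_1$ are meridians. The local systems are
$E_0=\F[[u',v']]$ and $E_1=\F[[U',T,T^{-1}]]$. The equivalence holds in
Heegaard diagrams for links, the basepoints of other components being
counted with their own variables~\cite[\S\S1.2--1.4]{ZemkeSurgery}. Take a
diagram for $J\cup K$, and apply Floer homology with the $\alpha$-curves.
This gives an exact sequence
$$H_*(\mathbb B)\longrightarrow H_*(\mathbb X)\longrightarrow H_*(\mathbb A),$$
whose terms correspond to $\beta_1^{E_1}$, $\beta_\lambda$ and
$\beta_0^{E_0}$ respectively.

The complex $\mathbb A$ is $\bC(Y,J\cup K)$. The complex $\mathbb X$ is that
of $(Y_J,K)$ with one additional basepoint, whose variable is $U'$. Free
stabilization identifies its homology with $\bH(Y_J,K)$, compatibly with
two-handle maps, and $U'$ then acts as $uv$ (see~\cite{MO,ZemkeGraph}). Let
$\Psi$ be the second map in the sequence. It counts triangles with a fixed
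morphism $\beta_\lambda\to\beta_0^{E_0}$ at one vertex. By associativity, it
commutes with the triangle maps of two-handles attached away from $J\cup K$.

The complex $\mathbb B$ is that of $(Y,K)$, again with the additional
basepoint, twisted by $E_1$. Since $Y$ is a rational homology sphere, the
twisting is trivial. Thus $\mathbb B$ is a direct product of copies of the
untwisted complex, indexed by the powers of $T$. On each factor, the map to
$\mathbb X$ counts the triangles of the two-handle cobordism. Each triangle
has a coefficient in $\F[[U']]$ which, apart from the usual basepoint
weights, depends only on its $\SpinC$ structure. So the image of
$H_*(\mathbb B)$ lies in the closure of $\sum_\st\Image F_\st$. This sum is a
submodule of a finitely generated $\bR$-module, and is therefore closed.

The sequence comes from a homotopy equivalence of complexes which is linear
in $u$ and $v$, so the argument also applies modulo $u$.
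\end{proof}

\section{The adjunction inequality}
\label{sec:Adjunction}

The goal of this section is the first part of Theorem~\ref{thm:Ideal}. We
begin by describing $I(\Kbar)$ as an annihilator.

\subsection{The residue map}

Let $K\subset S^3$, and write $C=C(K)$. Subscripts denote localization. The
modules $H_*(C_u)$, $H_*(C_v)$ and $H_*(C_{uv})$ are free of rank one over
$R_u$, $R_v$ and $R_{uv}$. Each has a unique generator of bidegree $(0,0)$,
and we use these generators to identify the modules with the rings. The
image of $H(K)$ in $R_{uv}$ lies in $R_u\cap R_v=R$. By the definition of
$V_s$, this image contains $u^jv^{j+s}$ exactly when $j\geq V_s(K)$. Hence it
is the ideal $I(K)$.

Let
$$E=R_{uv}/(R_u+R_v).$$
This is the injective hull of $R/\m$. It has the basis $u^{-a}v^{-b}$ for
$a,b\geq 1$, and the annihilator of $u^{-a}v^{-b}$ is $(u^a,v^b)$.

Let $x\in C$ be a cycle with $\gr_w(x)$ odd. The homologies of $C_v$ and
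$C_u$ lie in even degrees, so $x=\partial a=\partial b$ for some $a\in C_v$
and $b\in C_u$. The class of $a+b$ in $H_*(C_{uv})=R_{uv}$ is well defined
modulo $R_u+R_v$, and depends only on $[x]$. We denote it by $\ell_K[x]$.
Extending by zero in even degrees gives an $R$-linear {\em residue map}
$$\ell_K\colon H(K)\longrightarrow E.$$
Its image is a finitely generated submodule of $E$, so it is annihilated by a
power of $\m$.

\begin{lemma}
\label{lemma:Ann}
The annihilator of the image of $\ell_K$ is $I(\Kbar)$.
\end{lemma}

\begin{proof}
Both ideals are bigraded, so it suffices to consider monomials $f$. Let
$C^*=\Hom_R(C,R)\simeq C(\Kbar)$.

Suppose that $f\in I(\Kbar)$. Then there is a chain map $\phi\colon C\to R$
of even degree which induces multiplication by $f$ on
$H_*(C_{uv})=R_{uv}$. For $x$, $a$, $b$ as above, we get
$f\cdot[a+b]=\phi(a)+\phi(b)\in R_v+R_u$. Thus $f\ell_K=0$.

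For the converse, choose homogeneous cycles $\alpha\in C^*_v$ and
$\beta\in C^*_u$ representing the generators. Choose a homogeneous
$\gamma\in C^*_{uv}$ with $\partial\gamma=\alpha+\beta$. Then $\gamma$
defines a cycle in $C^*\otimes E=\Hom_R(C,E)$. It vanishes on elements of
even degree. On an odd cycle $x$, its value is
$$\gamma(\partial a)=\alpha(a)+\beta(a)\equiv\beta(a+b)=\ell_K[x]
\pmod{R_u+R_v}.$$
Since $E$ is injective, $H_*(\Hom_R(C,E))=\Hom_R(H(K),E)$. So if
$f\ell_K=0$, then $f\gamma$ is a boundary in $C^*\otimes E$. That is,
$$f\gamma=\partial\epsilon+\gamma_u+\gamma_v$$
for some $\epsilon\in C^*_{uv}$, $\gamma_u\in C^*_u$ and
$\gamma_v\in C^*_v$. Applying $\partial$, we find that
$f\alpha+\partial\gamma_v=f\beta+\partial\gamma_u$. This cycle lies in
$C^*_u\cap C^*_v=C^*$ and represents $f$. Thus $f\in I(\Kbar)$.
\end{proof}

\subsection{The residue of a slice disk}

Let $D\subset X^\circ$ be a slice disk for $K$ in the class $\xi$. Deleting a
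small ball centered on $D$ gives a cobordism $(W,A)$ from $(S^3,O)$ to
$(S^3,K)$. Let $t_\s\in H(K)$ be the image of $1\in H(O)=R$ under the map
associated to $\s$. Since $\chi(W)=\chi(X)-2$, (F3) shows that $t_\s$ has
bidegree $(d(\s)+1,\ d(\s-\xi)+1)$.

\begin{prop}
\label{prop:Residue}
If $\s$ is a jump for $\xi$, then
$$\ell_K(t_\s)=u^{-d(\s)/2-1}\,v^{-d(\s-\xi)/2-1}.$$
Otherwise, $\ell_K(t_\s)=0$.
\end{prop}

\begin{proof}
The integers $d=d(\s)$ and $d'=d(\s-\xi)$ have the same parity. If they are
odd, then $t_\s$ has even degree and $\ell_K(t_\s)=0$. If they are even and
one is negative, then $E$ vanishes in the bidegree $(d+2,d'+2)$ of
$\ell_K(t_\s)$. In neither case is $\s$ a jump. So we assume that $d$ and
$d'$ are even and non-negative, and write $e=u^{-d/2-1}v^{-d'/2-1}$.

Since $b_2^+(X)\geq 2$, there is a connected surface $\Sigma\subset W$ with
positive square and $\Sigma\cdot\xi=0$. By adding tubes along $A$, we make
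$\Sigma$ disjoint from $A$. Let $W_1$ be a collar of the incoming boundary,
joined along an arc to a tubular neighborhood of $\Sigma$. Write
$W=W_1\cup_NW_2$. Both pieces have $b_2^+>0$. Moreover, $N$ is a circle
bundle with non-zero Euler number, so $H^1(W_1)\to H^1(N)$ is onto. Hence
this cut can be used in~\eqref{eq:Mixed}. Note that $\s$ and $\s-\xi$ agree
on $W_1$, and that $A$ meets $N$ in an unknot.

Choose $y$ and $y'$ as in Subsection~\ref{subsec:Mixed}, and let $f_2$ be the
chain map of $(W_2,A\cap W_2,\s)$. By (F1) and (F2), $t_\s$ is represented by
$x=f_2(y\otimes 1)$. Thus $x=\partial c$, where
$c=f_2(y'\otimes 1)\in C_{uv}$. Choose homogeneous $a\in C_v$ and $b\in C_u$
with $\partial a=\partial b=x$.

The cycle $a+c$ has bidegree $(d+2,d'+2)$, so $[a+c]=\epsilon e$ in $R_{uv}$
for some $\epsilon\in\F$. Its image in $H_*(C_{uv}/C_v)=R_{uv}/R_v$ is the
class of $c$. When we set $v=1$, this module becomes $HF^+(S^3)$, and by
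(F2) the class of $c$ becomes $F^+_{W_2,\s}[y']$. Comparing
with~\eqref{eq:Mixed} gives $\epsilon=\Phi_X(\s)$. In the same way, setting
$u=1$ gives $[b+c]=\Phi_X(\s-\xi)\,e$. Adding the two, we obtain
$$\ell_K(t_\s)=\big(\Phi_X(\s)+\Phi_X(\s-\xi)\big)\,e.\qedhere$$
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:Ideal}(1)]
By Proposition~\ref{prop:Residue}, $\mathcal J_X(\xi)$ is the annihilator of
the elements $\ell_K(t_\s)$. By Lemma~\ref{lemma:Ann}, it therefore contains
$I(\Kbar)$.
\end{proof}

\section{A local modification}
\label{sec:Local}

The inclusion just proved can be strict only because $H(K)$ contains classes
other than the combinations of the $t_\s$. In this section we describe the
operation which will eliminate their effect.

\subsection{A two-bridge link}

\begin{lemma}
\label{lemma:Link}
There is an oriented link $\mathcal W=P\cup Q$ in $S^3$, and there are
circles $e_1,e_2$ in its complement, with the following properties.
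\begin{enumerate}
\item $P$ and $Q$ are unknots with linking number zero.
\item The $e_i$ bound disjoint disks which miss $Q$ and have algebraic
intersection number zero with $P$.
\item Surgery on $e_1$ and $e_2$ with coefficient $-1$ turns $\mathcal W$
into the unlink.
\item In Alexander bigrading $(0,0)$, the group $\HFLa(\mathcal W)$ lies in
Maslov degree $-2$.
\end{enumerate}
\end{lemma}

Here Maslov degrees are normalized as in~\cite{OSlinks}. Thus $\HFLa$ of the
two-component unlink lies in Alexander bigrading $(0,0)$, and in Maslov
degrees $0$ and $-1$.

\begin{proof}
Let $\mathcal W$ be the boundary of the linear plumbing of five unknotted
annuli with framings $2,-1,-1,-1,-1$. The last four are positive Hopf bands.
This is a two-bridge link with continued fraction
$[4,-2,-2,-2,-2]=24/5$. It has two unknotted components, with linking number
$\pm(2-1-1)=0$. In the corresponding four-plat diagram, the second and fourth
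twist regions involve only one of the components, which we call $P$.

Let $e_1$ and $e_2$ encircle the second and fourth bands. Then (2) holds.
Surgery with coefficient $-1$ changes the framings of these bands to zero.
The resulting continued fraction is $[4,0,-2,0,-2]=0$, which gives (3).

The symmetrized Seifert matrix is tridiagonal, with diagonal
$(4,-2,-2,-2,-2)$ and entries $\pm 1$ next to the diagonal. The lower
$4\times 4$ block is negative-definite, and its Schur complement is
$4+\frac45$. Thus the signature is $-3$. Now $\mathcal W$ is a non-split
alternating link. For such a link with two components and signature
$\sigma$, the group $\HFLa$ in Alexander bigrading $(A_1,A_2)$ lies in Maslov
degree $A_1+A_2+\frac12(\sigma-1)$, by~\cite[Theorem~1.3]{OSlinks}. This
gives (4).
\end{proof}

Let $Z$ be the cobordism from $(S^3,\mathcal W)$ to the empty set obtained as
follows. Attach two-handles along $e_1$ and $e_2$ with framing $-1$. Then cap
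off the resulting unlink with a four-ball containing two standard disks. We
decorate each disk with one arc. We use a $\SpinC$ structure whose first
Chern class is $1$ on each of the two exceptional spheres.

\begin{lemma}
\label{lemma:Z}
There is a model for $C(S^3,\mathcal W)$ on which the map
$F_Z\colon C(S^3,\mathcal W)\to S$ has image in $\n$.
\end{lemma}

\begin{proof}
Cancel generators in pairs until the differentials of $\mathcal W$ and of the
unlink vanish modulo $\n$. The map $F_Z$ factors through the map of the two
two-handles. By (F3), the latter preserves the Maslov and Alexander gradings.
Its reduction modulo $\n$ is therefore a grading-preserving map from
$\HFLa(\mathcal W)$ to $\HFLa$ of the unlink. This is zero by
Lemma~\ref{lemma:Link}(4).
\end{proof}

\subsection{Inserting the link}

View the unlink of Lemma~\ref{lemma:Link}(3) as the double of a trivial
two-strand tangle, with one strand of each half on each component. One of the
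two balls can be taken to be a thin neighborhood of an arc joining the
components, disjoint from the surgery solid tori. Let $B$ be the other ball.
Undoing the surgeries gives a tangle $\mathcal T\subset B$, whose closure is
$\mathcal W$. We push the disks of Lemma~\ref{lemma:Link}(2) off the arc,
over its endpoint on $P$. They then lie in $B$, and still satisfy that
condition. Thus surgery on the $e_i$ turns $\mathcal T$ into the trivial
tangle, by twists which fix $\partial B$ and a neighborhood of the strand of
$Q$.

\begin{defn}
Let $L\subset Y$ be a framed link, $J$ one of its components, and $K$ a knot
in $Y-L$. Choose a ball meeting $L\cup K$ in a trivial tangle, with one
strand on $K$ and one on $J$. Replace this tangle by $\mathcal T$, placing
the strand of $Q$ on $J$. The framed link $L$ is unchanged, and $K$ becomes a
new knot $K'$. We say that $K'$ is obtained by an {\em insertion along $J$}.
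A {\em modification} of $K$ is the result of a finite sequence of insertions.
\end{defn}

Let $Y'$ be obtained by surgery on any sublink of $L$. Attaching two-handles
along $e_1$ and $e_2$ gives a cobordism from $(Y',K')$ to $(Y',K)$. Its
underlying manifold is $(Y'\times[0,1])\#2\CPbar$, and its annulus is
disjoint from the exceptional spheres in homology. Using the $\SpinC$
structure on $Z$ chosen above, and summing over $\SpinC(Y')$, we obtain a map
$$\rho\colon C(Y',K')\longrightarrow C(Y',K).$$
For a modification, we let $\rho$ be the composite of these maps. The same
handles also define a map $\rho\colon C(Y,J\cup K')\to C(Y,J\cup K)$.

\begin{lemma}
\label{lemma:Rho}
Let $K'$ be a modification of $K$.
\begin{enumerate}
\item $K'$ is isotopic to $K$ in $Y$, and homologous to $K$ in $Y-L$.
\item The maps $\rho$ commute with the maps $F_\st$ given by attaching a
two-handle along a component of $L$, between rational homology spheres.
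\item If $K$ is null-homologous in $Y'$, then $\rho$ preserves the bigrading.
On setting $u=1$ or $v=1$, it becomes homotopic to the identity of
$CF^-(Y')$.
\item If $Y'=S^3$, then $\ell_{K'}=\ell_K\circ\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider one insertion. Since $P$ is unknotted, its strand is
standard in $B$ once the other strand is erased. Together with
Lemma~\ref{lemma:Link}(2), this proves (1). For (2), both composites are the
map of the same cobordism, with the same $\SpinC$ structure. Part (3) follows
from (F2), (F3) and the blow-up formula~\cite[Theorem~3.7]{OStri}. By (3),
when $Y'=S^3$ the map $\rho$ preserves the generators of the three localized
homologies. Now (4) follows from the definition of the residue.
\end{proof}

Thus $\rho$ is an isomorphism wherever $u$ or $v$ is invertible. For the link
$J\cup K$, on the other hand, it vanishes to high order at the origin.

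\begin{prop}
\label{prop:Deep}
Let $K_r$ be obtained from $K$ by $r$ insertions along $J$, in disjoint
balls. Then
$$\rho\colon C(Y,J\cup K_r)\longrightarrow C(Y,J\cup K)$$
is chain homotopic to a map with image in $\n^r C(Y,J\cup K)$.
\end{prop}

\begin{proof}
Let $V$ be the link cobordism defining $\rho$. For each of the $r$ balls
$B$, consider the product of $B$ with a subinterval of $[0,1]$, together with
the two handles attached to it. We may take these pieces to lie in the
interior of $V$. Each meets each of the two annuli in a disk. Its boundary
link is the union of $\mathcal T$ with the trivial tangle, which is
$\mathcal W$, and the piece is a copy of $Z$. Isotope the dividing arcs on
each annulus so that one of them crosses each of the $r$ disks once, and the
other misses the disks. The copies of $Z$ then have the decoration used in
Lemma~\ref{lemma:Z}.

Let $V_0$ be the complement of these copies. It is a decorated cobordism from
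$(Y,J\cup K_r)$ to the disjoint union of $(Y,J\cup K)$ and $r$ copies of
$(S^3,\mathcal W)$. By (F1),
$$\rho\simeq\big(\mathrm{Id}\otimes F_Z\otimes\dots\otimes F_Z\big)\circ
F_{V_0},$$
where the tensor products are over $S$. By Lemma~\ref{lemma:Z}, each of the
$r$ factors $F_Z$ has image in $\n$.
\end{proof}

\section{Approximating two-handles}
\label{sec:Approx}

We prove Theorem~\ref{thm:Approx}, starting with the case of one handle. The
arguments of this section apply without change after setting $u=0$.

\begin{prop}
\label{prop:OneHandle}
Suppose that $Y$ and $Y_J$ are rational homology spheres, and let $K_r$ be as
in Proposition~\ref{prop:Deep}. Given $M\geq 1$, we have
$$\rho\big(H(Y_J,K_r)\big)\subset\sum_\st\Image F_\st+\m^MH(Y_J,K)$$
for all sufficiently large $r$.
\end{prop}

\begin{proof}
Completion does not change $H(Y_J,K)/\m^MH(Y_J,K)$, so we may work with
completed modules. Let $\bH=\bH(Y_J,K)$ and $\mathbb A=\bC(Y,J\cup K)$. Let
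$N_r\subset\bH$ consist of the classes $x$ for which $\Psi(x)$ is
represented by a cycle in $\n^r\mathbb A$, where $\Psi$ is the map of
Proposition~\ref{prop:Surgery}. The $N_r$ form a decreasing sequence of
$\bR$-submodules.

The circles $e_i$ lie in the complement of $J\cup K_r$, so $\Psi$ commutes
with $\rho$. Proposition~\ref{prop:Deep} then gives
\begin{equation}
\label{eq:InNr}
\rho\big(\bH(Y_J,K_r)\big)\subset N_r.
\end{equation}

If $x\in\bigcap_rN_r$, then a cycle representing $\Psi(x)$ lies in
$\n^r\mathbb A+\partial\mathbb A$ for every $r$. By Krull's intersection
theorem, applied to the finitely generated module
$\mathbb A/\partial\mathbb A$, this cycle is a boundary. Thus
$\bigcap_rN_r=\Ker\Psi$.

We now use Chevalley's lemma: in a finitely generated module over a complete
Noetherian local ring, a decreasing sequence of submodules with trivial
intersection eventually lies in any given power of the maximal ideal times
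the module. Applied to $\bH/\Ker\Psi$, it shows that
$N_r\subset\Ker\Psi+\m^M\bH$ for large $r$. The result follows
from~\eqref{eq:InNr} and the inclusion
$\Ker\Psi\subset\sum_\st\Image F_\st$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:Approx}]
Let $G_i\subset H(Y_i,K)$ be the sum of the images of the maps from
$H(Y_0,K)$ given by the first $i$ handles. Write $F_{i,\st}$ for the maps of
the $i$th handle. Since all the $Y_i$ are rational homology spheres, the
composition law gives $G_i=\sum_\st F_{i,\st}(G_{i-1})$. We construct, by
induction on $i$, a modification $K^{(i)}$ of $K$ in $Y_0-L$ whose map
$\rho_i$ satisfies
\begin{equation}
\label{eq:Induct}
\rho_i\big(H(Y_i,K^{(i)})\big)\subset G_i+\m^MH(Y_i,K).
\end{equation}
For $i=0$, take $K^{(0)}=K$.

Given $K^{(i-1)}$, apply Proposition~\ref{prop:OneHandle} to the link
$J_i\cup K^{(i-1)}$ in $Y_{i-1}$. The balls used for the insertions can be
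chosen in $Y_0$, away from the other components of $L$. We obtain a knot
$K^{(i)}$, and a map $\rho'$ with
$$\rho'\big(H(Y_i,K^{(i)})\big)\subset
\sum_\st F_{i,\st}\big(H(Y_{i-1},K^{(i-1)})\big)+\m^MH(Y_i,K^{(i-1)}).$$
Now apply $\rho_{i-1}$, which commutes with the $F_{i,\st}$ by
Lemma~\ref{lemma:Rho}(2). By the inductive hypothesis, the image of
$\rho_i=\rho_{i-1}\circ\rho'$ lies in
$$\sum_\st F_{i,\st}\big(G_{i-1}+\m^MH(Y_{i-1},K)\big)+\m^MH(Y_i,K).$$
This proves~\eqref{eq:Induct}. The case $i=n$ is the theorem.
\end{proof}

The hypothesis on the intermediate manifolds is not a restriction.

\begin{lemma}
\label{lemma:Slides}
Let $W$ be a two-handle cobordism between rational homology spheres. After
handleslides, all the intermediate manifolds $Y_i$ are rational homology
spheres.
\end{lemma}

\begin{proof}
The rational linking matrix of $L$ defines a non-degenerate symmetric form on
$\mathbb Q^n$. An orthogonal basis gives a complete flag of non-degenerate
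subspaces. Choose a basis of $\Z^n$ adapted to this flag, and realize it by
sliding, reordering and reorienting the handles. Then all the leading
principal minors of the linking matrix are non-zero, as required.
\end{proof}

\section{Sharpness}
\label{sec:Sharp}

We now combine the approximation theorem with the calculation of
Section~\ref{sec:Adjunction}.

\begin{proof}[\bf Proof of Theorem~\ref{thm:Ideal}(2)]
Write $X^\circ$ as $B^4$ with two-handles attached along a link
$L\subset S^3$, chosen as in Lemma~\ref{lemma:Slides}. An unknot in $S^3-L$
bounds a standard disk in $B^4$. Viewed in $\partial X^\circ$, it is
therefore slice in $X^\circ$. The class of the disk is determined by the
linking numbers with the components of $L$, and every class occurs for a
suitable band sum of meridians. Choose such an unknot $K$ for the class
$\xi$. We use the same letter for the knot it gives in $\partial X^\circ$.

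Choose $M$ so that $\m^M$ annihilates the image of $\ell_K$, and let $K'$ be
the modification given by Theorem~\ref{thm:Approx}. By
Lemma~\ref{lemma:Rho}(1), $K'$ is again an unknot in $\partial B^4$, with the
same linking numbers. So in $\partial X^\circ$ it is slice in the class
$\xi$.

The knot Floer homology of the unknot is $R$, so the image of $F_{W,\s}$ is
$R\,t_\s$. Thus
$$\rho\big(H(K')\big)\subset\sum_\s R\,t_\s+\m^MH(K).$$
Applying $\ell_K$ and using Lemma~\ref{lemma:Rho}(4), we get
$$\Image\ell_{K'}\subset\sum_\s R\,\ell_K(t_\s).$$
By Proposition~\ref{prop:Residue}, the right-hand side is annihilated by
$\mathcal J_X(\xi)$. Lemma~\ref{lemma:Ann} now gives
$\mathcal J_X(\xi)\subset I(\overline{K'})$. The opposite inclusion is the
first part of the theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:Sharp}]
For any knot, $\nu^+(\Kbar)$ is the least $s\geq 0$ with $v^s\in I(\Kbar)$.
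By Theorem~\ref{thm:Ideal}, its minimum over the knots which are slice in the
class $\xi$ is the least $s$ with $v^s\in\mathcal J_X(\xi)$. If there are no
basic classes, then there are no jumps, and this number is zero.

Suppose that there are basic classes. The number in question is then the
largest value of $\frac12d(\s-\xi)+1$ over the jumps $\s$, provided that
there is a jump. Note that
\begin{equation}
\label{eq:Dim}
d(\s-\xi)=d(\s)-\langle c_1(\s),\xi\rangle+\xi\cdot\xi.
\end{equation}
Let $\mu$ be the maximum of $d(\s-\xi)$ over the basic classes $\s$. After
conjugation, any basic class satisfies $\langle c_1(\s),\xi\rangle\leq 0$.
Since $\xi\cdot\xi>0$, Equation~\eqref{eq:Dim} shows that
\begin{equation}
\label{eq:Strict}
d(\s)<\mu\quad\text{for every basic class }\s.
\end{equation}

Choose a basic class $\s$ with $d(\s-\xi)=\mu$. By~\eqref{eq:Strict},
$\mu>0$ and $\s-\xi$ is not basic. So $\s$ is a jump. Conversely, let $\s$ be
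any jump. If $\s$ is basic, then $d(\s-\xi)\leq\mu$ by definition. If not,
then $\s-\xi$ is basic, and $d(\s-\xi)<\mu$ by~\eqref{eq:Strict}. The minimum
of $\nu^+(\Kbar)$ is therefore $\frac12\mu+1$. Finally,
Equation~\eqref{eq:Dim} and conjugation give
$$\mu=\xi\cdot\xi+\max_\s\big(\langle c_1(\s),\xi\rangle+d(\s)\big).\qedhere$$
\end{proof}

\begin{remark}
\label{rmk:Handles}
The hypothesis that $X$ is perfect enters in two ways. The absence of
three-handles ensures that the modified knot lies in $S^3$. The absence of
one-handles ensures that each two-handle can be attached along a rationally
null-homologous knot. For a homologically essential knot, the complex
$\mathbb B$ in Proposition~\ref{prop:Surgery} is non-trivially twisted, and
our description of $\Ker\Psi$ no longer applies.
\end{remark}

\section{Applications}
\label{sec:Applications}

It remains to prove the three corollaries stated in the introduction.

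\subsection{Vanishing and simple type}

\begin{proof}[\bf Proof of Corollary~\ref{cor:SimpleType}]
The invariant $V_0(\Kbar)$ is the least $j$ with $(uv)^j\in I(\Kbar)$. By
Theorem~\ref{thm:Ideal}, its minimum is the least $j$ with
$(uv)^j\in\mathcal J_X(\xi)$. This is zero if there are no jumps. Otherwise
it is the largest value of
$$1+\tfrac12\min\big(d(\s),d(\s-\xi)\big)$$
over the jumps $\s$.

Suppose that there are basic classes, and let $\delta$ be the largest value
of $d$ on them. For each jump, one of $\s$ and $\s-\xi$ is basic, so the
displayed number is at most $1+\frac12\delta$. On the other hand, choose a
basic class with $d(\s)=\delta$ and $\langle c_1(\s),\xi\rangle\leq 0$. Then
$d(\s-\xi)>\delta$, by~\eqref{eq:Dim}. So $\s$ is a jump, and it realizes the
bound.

The two numbered statements follow, because an embedding of the $n$-framed
trace of $\Kbar$ in $X$ is the same as a slice disk for $K$ in a class of
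square $n$.
\end{proof}

\subsection{$H$-slice knots}

In both of the remaining proofs, we write the four-manifold as $B^4$ with
two-handles attached along a link $L$, chosen as in Lemma~\ref{lemma:Slides}.
We apply Theorem~\ref{thm:Approx} to an unknot $O$ which is split from $L$.
Every modification of $O$ is $H$-slice, by Lemma~\ref{lemma:Rho}(1). By (F2),
the maps of the cobordism for $O$ have the form $F^-_{W,\s}\otimes 1$.

\begin{proof}[\bf Proof of Corollary~\ref{cor:Tau}]
Since $b_2^+>0$, each map $F^-_{W,\s}\colon\F[U]\to\F[U]$ is zero. So for
every $M$, there is an $H$-slice knot $K'$ for which
$\rho\colon H(K')\to H(O)=R$ has image in $\m^M$. By
Lemma~\ref{lemma:Rho}(3), this image is $I(K')$. Hence $2V_0(K')\geq M$.

Setting $u=0$ instead, we obtain an $H$-slice knot $K'$ for which
$$\rho\colon H_*\big(C(K')/u\big)\longrightarrow\F[v]$$
has image in $(v^M)$. The source contains a non-torsion class of Alexander
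grading $\tau(K')$. By Lemma~\ref{lemma:Rho}(3), its image is non-zero and
has the same Alexander grading. Thus the image is $v^{\tau(K')}$, and
$\tau(K')\geq M$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:Relative}]
Set $u=0$, so that the knot Floer homology of $(Y,O)$ is $\HFa(Y)[v]$. Take
$M=1$ in Theorem~\ref{thm:Approx}. We obtain a knot $K'\subset Y$, $H$-slice
in $W$, for which the image of $\rho$ lies in
$\widehat I(W)+v\,\HFa(Y)[v]$.

Suppose that $K'$ is $H$-slice in $W'$, and let $\s\in\SpinC(W')$. The slice
disk defines a class $t$ in the knot Floer homology of $(Y,K')$, and $t$ has
Alexander grading zero by (F3). Hence $\rho(t)$ is a constant polynomial in
$v$, and it lies in $\widehat I(W)$. Setting $v=1$, and using (F2) and
Lemma~\ref{lemma:Rho}(3), we see that this constant is
$\widehat F_{W',\s}(1)$.
\end{proof}

\end{document}
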